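\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sys}{\mathrm{Sys}}
\newcommand{\cC}{\mathcal{C}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Linear Systoles and Coboundary Expansion on a Fixed Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $k\geq4$ and $l\geq13$ we construct arbitrarily large bounded degree triangulations of $S^k\times S^l$ in which every homologically non-trivial $\F$-cycle of dimension $k$ or $l$ contains a constant fraction of the faces. Thus Gromov's mod $2$ systolic inequality fails on a fixed manifold by the largest possible margin, and the homological quantum code of a fixed manifold can have linear distance. We also construct bounded degree triangulations of $S^m$, $m\geq 2d+2$, whose $d$-skeletons are coboundary expanders, and hence have the topological overlapping property.
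\end{abstract}

\section{Introduction}

Evra and Kaufman \cite{EK} constructed bounded degree cosystolic expanders in every dimension. In their complexes every non-trivial cocycle has linear size, and they point out that a matching bound for cycles is what one needs for quantum codes. Since then, both quantum codes of linear distance \cite{PK} and bounded degree coboundary expanders \cite{OAI} have been found. All these objects are built on finite quotients of an infinite complex, and their topology changes with their size. We show that this change of topology is unnecessary. Both phenomena occur on a single manifold, where only the triangulation varies.

\subsection{Gromov's systolic question}
Homology has coefficients in $\F$ unless stated otherwise, and $|X|$ is the number of cells of $X$.

\begin{dfn}
For a homology or cohomology class $z$ of a finite cell complex $X$, let $|z|$ be the least number of cells in the support of a cycle or cocycle representing $z$. The {\em systole} $\Sys_k(X)$ and the {\em cosystole} $\Sys^k(X)$ are the minima of $|z|$ over the non-zero classes of $H_k(X)$ and $H^k(X)$.
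\end{dfn}

Gromov asked whether the product of the mod $2$ systoles of a closed manifold in two complementary dimensions is at most a constant times its volume (see \cite{Gro1,Fre}). Freedman \cite{Fre} and Freedman, Meyer and Luo \cite{FML} showed that it is not, on $S^2\times S^1$ and $S^2\times S^2$. Their examples exceed the volume by a power of its logarithm. Freedman and Hastings \cite{FH} later gained a power of the volume, by turning quantum codes into $11$-manifolds of bounded geometry. These manifolds inherit the homology of an integral lift of the code, so their topological type is not controlled. For the pair of dimension one and codimension one, no power can be gained \cite{ABG}. This leaves the following quantitative form of the question.

\begin{que}\label{que}
Is there a closed $m$-manifold with arbitrarily large bounded degree triangulations $M$ such that $H_k(M)\neq0$ and $\Sys_k(M)\cdot\Sys_{m-k}(M)\geq c|M|^{1+\epsilon}$? How large can $\epsilon$ be?
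\end{que}

Each systole is at most $|M|$, so $\epsilon\leq1$. We know of no earlier example with $\epsilon>0$. Our main result attains $\epsilon=1$.

\begin{thm}[Main Theorem]\label{thm-main}
For every $k\geq4$ and $l\geq13$ there are $c>0$ and an infinite family of bounded degree PL triangulations $M_t$ of $S^k\times S^l$ such that
\begin{equation}
\Sys_i(M_t)\geq c|M_t|\quad\mbox{and}\quad \Sys^i(M_t)\geq c|M_t|\qquad\mbox{for } i=k,l.
\end{equation}
\end{thm}

The homological code of a complex in degree $k$ has a qubit on each $k$-face and a check on each face of dimension $k\pm1$. Its distance is $\min(\Sys_k,\Sys^k)$, so we obtain:

\begin{cor}
For $k\geq4$ and $l\geq13$, the manifold $S^k\times S^l$ carries an infinite family of homological quantum LDPC codes of linear distance.
\end{cor}

\subsection{Spheres as coboundary expanders}
Gromov \cite{Gro2} also asked for bounded degree complexes with the topological overlapping property. These were found in \cite{KKL} in dimension two, and in \cite{EK} in every dimension. Bounded degree coboundary expanders of every dimension were constructed in \cite{OAI}. Adiprasito, Lackenby, Souto and Yashfe \cite{ALSY} showed that spheres of dimension at least three have bounded degree triangulations whose dual graphs are expanders. We extend this to high dimensional expansion.

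\begin{thm}\label{thm-sphere}
For every $d\geq2$ and $m\geq2d+2$ there are $\epsilon,c>0$ and an infinite family of bounded degree PL triangulations $\Sigma_t$ of $S^m$ whose $d$-skeletons are $\epsilon$-coboundary expanders. In particular, every continuous map $\Sigma_t\to\mathbb{R}^d$ has a fiber which meets at least $c|\Sigma_t|$ of the $d$-faces.
\end{thm}

This theorem takes the complexes of the preprint \cite{OAI} as input. Theorem \ref{thm-main} does not use them.

\subsection{Codes with one logical qubit}
Three things prevent the manifolds built from good quantum codes from having a fixed topological type: the $\F$-homology, the odd torsion, and the fundamental group. Each must be removed at linear cost, without creating a small non-trivial cycle or cocycle.

To control the $\F$-homology we construct codes of linear distance with exactly one logical qubit (Theorem \ref{thm-code}). They belong to the family of lifted product codes on left-right Cayley complexes \cite{BE,PK,DELLM,LZ}. Their distance bound follows the method of Dinur, Hsieh, Lin and Vidick \cite{DHLV}, and uses the robustness of random tensor codes \cite{KP,DHLV}. What we add is an exact computation of the homology over a tower of $2$-groups, with a generator that lifts to an invariant integral cocycle. Expanding complexes over $2$-groups are also used in the full-rank constructions of \cite{AIRT}.

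To remove the odd torsion we glue in a cylinder by a map of degree two. This map is an equivalence at odd primes, while mod $2$ chains do not see it at all.

To remove the fundamental group we attach the mapping telescope of the tower, whose size is a geometric sum. We do not claim this use of a tower of coverings as new. As far as we know it is due to Lackenby and Souto, in their work on expanding spheres (cf.\ \cite{ALSY}).

\subsection{Organization of the paper}
Section \ref{sec-pre} collects facts on bounded complexes and their thickenings. The codes are constructed in Section \ref{sec-code}. Theorem \ref{thm-main} is proved in Section \ref{sec-main}, and Theorem \ref{thm-sphere} in Section \ref{sec-sphere}.

\section{Preliminaries on complexes and thickenings}\label{sec-pre}
Our objects come in families indexed by $t$. The word ``bounded'', the notation $O(\cdot)$ and the constants $c,C>0$ always refer to bounds independent of $t$. For PL topology we refer to \cite{RS}.

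\subsection{Bounded complexes}
Let $\langle e\rangle$ be the smallest subcomplex containing a cell $e$.

\begin{dfn}
A family of finite CW complexes is {\em bounded} if each $\langle e\rangle$ has boundedly many cells, and each cell lies in $\langle e\rangle$ for boundedly many $e$. A continuous map between bounded complexes is {\em bounded} if the image of each open cell meets boundedly many open cells, and each open cell of the target meets the images of boundedly many open cells.
\end{dfn}

For simplicial complexes, bounded means of bounded degree. If $p:X\to T$ and $p':X'\to T$ are bounded, then every $f:X\to X'$ with $p'f=p$ is bounded.

\begin{lem}\label{lem-norm}
If $f:X\to X'$ is bounded, then $|f_*z|\leq C|z|$ and $|f^*\xi|\leq C|\xi|$ for all $z\in H_k(X)$ and $\xi\in H^k(X')$.
\end{lem}
\begin{proof}
The class $z$ comes from a subcomplex with $O(|z|)$ cells. The image of this subcomplex lies in a subcomplex with $O(|z|)$ cells, which carries $f_*z$.

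Let $E$ be the support of a smallest cocycle in $\xi$. The cells $e'$ with $\langle e'\rangle\cap E=\emptyset$ form a subcomplex $A'$ on which $\xi$ vanishes. The cells $e$ with $f(\langle e\rangle)\subset A'$ form a subcomplex $A$ which omits $O(|\xi|)$ cells. Since $f^*\xi$ vanishes on $A$, it is represented by a cocycle supported outside $A$.
\end{proof}

Apply the lemma to the identity map between a bounded PL triangulation of a closed manifold and its dual cell decomposition. It follows that Poincar\'e duality preserves $|\cdot|$ up to a bounded factor.

\subsection{Telescopes}
\begin{dfn}
A {\em tower} is a sequence of coverings $Y_0\leftarrow Y_1\leftarrow\cdots$ of finite connected simplicial or square complexes, whose degrees are bounded and at least $2$. Its {\em telescope} $T_t$ is the union of the mapping cylinders of $Y_t\to\dots\to Y_0\to Y_{-1}$, where $Y_{-1}$ is a point.
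\end{dfn}

The complex $T_t$ is bounded and contractible. It contains $Y_t$ and has $O(|Y_t|)$ cells.

\subsection{Filling inequalities}
For a cochain $f$, let $|f|$ be the size of its support. In degree $0$ the coboundaries are the constant functions.

\begin{dfn}
A bounded family $X$ {\em expands in degree $i$} if for every $i$-cochain $f$ there is a coboundary $b$ with $|f+b|\leq C|\delta f|$.
\end{dfn}

In a pure complex of bounded degree all the weights of \cite{EK} are comparable to $1/|X|$. So a bounded family of pure $d$-complexes consists of $\epsilon$-coboundary expanders, for some fixed $\epsilon>0$, exactly when it expands in degrees $0,\dots,d-1$.

\begin{lem}\label{lem-transfer}
Let $r:C_*(X')\to C_*(X)$ and $s:C_*(X)\to C_*(X')$ be augmentation preserving chain maps in degrees at most $i+1$, with $1+sr=\partial h+h\partial$ in degrees at most $i$. Suppose that the matrices of $r,s,h$ have boundedly many non-zero entries in each row and column. If $X$ expands in degree $i$, then so does $X'$.
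\end{lem}
\begin{proof}
Given $f$, write $s^*f=b+e$ with $b$ a coboundary and $|e|\leq C|s^*\delta f|$. Then
$f=(r^*b+\delta h^*f)+(r^*e+h^*\delta f)$.
The first term is a coboundary, and the second has size $O(|\delta f|)$.
\end{proof}

In particular, expansion passes from a regular cell complex to its barycentric subdivision, using the usual chain equivalences carried by the closed cells.

\subsection{Thickenings}
We write $Z'$ and $Z''$ for the first two barycentric subdivisions in this subsection.

\begin{pro}\label{pro-thick}
Let $Z$ be a bounded family of simplicial complexes of dimension at most $n$, where $n\geq3$, and let $q\geq2n+1$. There is a bounded family of compact triangulated PL $q$-manifolds $N(Z)$, with $O(|Z|)$ faces and with $Z''$ as a subcomplex of the interior, such that:
\begin{enumerate}
\item If $Z$ is contractible, then $N(Z)$ is a PL ball.
\item If $Z$ expands in degree $i\leq q-n-2$, then so does $\partial N(Z)$.
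\end{enumerate}
\end{pro}
\begin{proof}
Let $S$ be the boundary of a cyclic $(q+1)$-polytope with a large fixed number of vertices. Any $n+1$ of its vertices span a face. Color the vertices of $Z$ by those of $S$, with different colors at distance one or two. This gives a simplicial map $\kappa:Z\to S$ which is injective on every closed star.

A {\em flag} is a non-empty chain of non-empty faces. Let $N(Z)$ be the order complex of the poset of pairs $(\phi,\sigma)$, where $\phi$ is a flag of $S$, $\sigma\in Z$ and $\kappa(\sigma)=\min\phi$. The order is
\[
(\phi,\sigma)\leq(\phi',\sigma')\iff \phi\subset\phi'\mbox{ and }\sigma'\subset\sigma.
\]
This complex is bounded, and $\psi\mapsto(\kappa\psi,\min\psi)$ embeds $Z''$ in it.

Fix $(\phi,\sigma)$, and let $A$ be the closed star of $\sigma$. Every pair comparable to $(\phi,\sigma)$ has its second entry in $A$. The pairs with second entry in $A$ span a copy of the simplicial neighborhood of $\kappa(A)''$ in $S''$, which is a regular neighborhood. On the star of $(\phi,\sigma)$ this identification takes $Z''$ to $\kappa(A)''$. Hence $N(Z)$ is a PL manifold, and its boundary is spanned by the vertices outside $Z''$.

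Define $r(\phi,\sigma)=\{\tau\in Z:\ \tau\supset\sigma,\ \kappa(\tau)\in\phi\}$. This is an order preserving retraction onto $Z''$ with $r(x)\leq x$, so it is a homotopy equivalence. The complement of $Z''$ deformation retracts to $\partial N(Z)$, and $Z''$ has codimension at least $3$. So if $Z$ is contractible, then $N(Z)$ is contractible with simply connected boundary. The $h$-cobordism theorem gives (1).

For a flag $\psi$ of $Z$, let $F(\psi)\subset\partial N(Z)$ be spanned by the vertices $x$ with $r(x)\supset\psi$. These vertices correspond to the flags of $S$ which contain $\kappa\psi$ and are not images of flags containing $\psi$. So $F(\psi)$ is homotopy equivalent to the link of $\kappa\psi$ in $S'$, with the image of the link of $\psi$ in $Z'$ removed. This is a sphere of dimension $q-|\psi|$ minus a subcomplex of dimension at most $n-|\psi|$. By Alexander duality it has no reduced homology in degrees at most $q-n-2$.

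The acyclic carrier lemma now gives a chain map $s:C_*(Z'')\to C_*(\partial N(Z))$ in degrees at most $i+1$, which sends a face $\psi_0\subset\psi_1\subset\cdots$ into $F(\psi_0)$. It also gives a homotopy from $sr$ to $1$ in degrees at most $i$, which sends a face $x_0<x_1<\cdots$ into $F(r(x_0))$. The carriers have bounded size and bounded overlap, so Lemma \ref{lem-transfer} gives (2).
\end{proof}

\section{Codes with one logical qubit}\label{sec-code}

\subsection{The tower}
Let $\Lambda$ be the kernel of $SL_3(\Z)\to SL_3(\Z/2)$, and let $G_t$ be its image modulo $2^{t+1}$. Then $|G_t|=2^{8t}$. Fix a finite symmetric generating set of $\Lambda$ containing the identity. List all the words of some large fixed length, with repetitions, as $s_1,\dots,s_\Delta$. Since $\Lambda$ has property (T), the operators of averaging over the left translations, or over the right translations, by the $s_a$ have norm at most $\lambda$ on the real functions of mean zero on every $G_t$. Here $\lambda\to0$ and $\Delta\to\infty$ as the length grows.

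Write $G=G_t$. The square complex $Y_t$ has vertices $(g,x,y)\in G\times\{0,1\}^2$. For $a,b\in\{1,\dots,\Delta\}$ it has:
\begin{itemize}
\item a horizontal edge labeled $a$ from $(g,0,y)$ to $(s_ag,1,y)$;
\item a vertical edge labeled $b$ from $(g,x,0)$ to $(gs_b,x,1)$;
\item a square labeled $(a,b)$ with corners $(g,0,0)$, $(s_ag,1,0)$, $(s_ags_b,1,1)$, $(gs_b,0,1)$.
\end{itemize}
Each vertex lies in exactly one square with each label. The $Y_t$ form a tower, and $Y_0=\Theta\times\Theta$, where $\Theta$ is the graph with two vertices joined by $\Delta$ edges.

\subsection{The local codes}
\begin{dfn}
A pair of subspaces $U,V\subset\F^\Delta$ is {\em $\rho$-robust} if the following holds. Whenever a $\Delta\times\Delta$ matrix is a sum $K+R$, with the columns of $K$ in $U$ and the rows of $R$ in $V$, the summands can be chosen so that
\begin{equation}
\rho\Delta\,\big(\#\{\mbox{non-zero columns of }K\}+\#\{\mbox{non-zero rows of }R\}\big)\leq|K+R|.
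\end{equation}
\end{dfn}

\begin{thm}[\cite{KP}; see also \cite{DHLV}]\label{thm-robust}
There is $\rho\in(0,1)$ such that two independent uniformly random subspaces of $\F^\Delta$, of prescribed dimensions between $\Delta/4$ and $3\Delta/4$, form a $\rho$-robust pair with probability tending to $1$ as $\Delta\to\infty$.
\end{thm}

For $w\in\F^\Delta$ and a homomorphism $\chi:G_t\to\F$, put $w_\chi=(w_a\chi(s_a))_a\in\F^\Delta$.

\begin{lem}\label{lem-local}
One can choose the $s_a$ with $\lambda\leq\rho/4$, and subspaces $U_0,U_1,V_0,V_1\subset\F^\Delta$, such that:
\begin{enumerate}
\item All the pairs $(U_x,V_y)$ and $(U_x^\perp,V_y^\perp)$ are $\rho$-robust.
\item $V_0\cap V_1=0$ and $\dim V_0+\dim V_1=\Delta-1$.
\item $U_0\cap U_1=\{0,w\}$ with $w\ne0$, and $w_\chi\notin U_0+U_1$ for every $t$ and every non-zero homomorphism $\chi:G_t\to\F$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $w\neq0$ uniformly. Then choose $(U_0,U_1)$ uniformly among the pairs of subspaces of dimension $\lfloor\Delta/3\rfloor$ with intersection $\{0,w\}$. Independently, choose $(V_0,V_1)$ uniformly subject to (2) and $\dim V_0=\lfloor\Delta/2\rfloor$. By $GL_\Delta(\F)$-invariance each of the four subspaces is uniformly distributed. So (1) holds with probability tending to $1$.

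If $\chi\neq0$, then $(-1)^\chi$ is a mean zero eigenfunction of the averaging operator. As $\lambda\leq1/2$, each value of $\chi$ is taken by at least $\Delta/4$ of the $s_a$. Hence $w_\chi\in\{0,w\}$ with probability $O(2^{-\Delta/4})$. Given $w$, a vector outside $\{0,w\}$ lies in $U_0+U_1$ with probability at most $2^{-\Delta/3}$. Finally, each $\chi$ is determined by a homomorphism $\Lambda\to\F$, and the number of these is finite and independent of $\Delta$.
\end{proof}

These choices are fixed from now on. We also fix $b_0$ such that the standard vector $e_{b_0}$ is not in $V_0+V_1$.

\subsection{The cochain complex}
Choose a basis of each $U_x$ which starts with $w$, and a basis of each $V_y$. Lift these bases to the columns of integer matrices with entries $0,1$. They define maps $u_x:A_x\to\Z^\Delta$ and $v_y:B_y\to\Z^\Delta$ on based free abelian groups. Put $A=A_0\oplus A_1$ and $B=B_0\oplus B_1$. Let $\hat w\in A$ be the sum of the first basis vectors of $A_0$ and $A_1$.

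Define $\alpha:\Z^G\otimes A\to\Z^G\otimes\Z^\Delta$ and $\beta:\Z^G\otimes B\to\Z^G\otimes\Z^\Delta$ by
\begin{equation}
\begin{split}
(\alpha f)(g)_a&=(u_1f_1(s_ag))_a-(u_0f_0(g))_a,\\
(\beta f)(g)_b&=(v_1f_1(gs_b))_b-(v_0f_0(g))_b.
\end{split}
\end{equation}
Left and right translations commute. So, letting $\alpha$ and $\beta$ act on different tensor factors, we get a cochain complex $\cC=\cC_t$ in degrees $0,1,2$:
\begin{equation}
\Z^G\otimes A\otimes B\ \xrightarrow{(\alpha,\beta)}\
(\Z^G\otimes\Z^\Delta\otimes B)\oplus(\Z^G\otimes A\otimes\Z^\Delta)\ \xrightarrow{\beta-\alpha}\
\Z^G\otimes\Z^\Delta\otimes\Z^\Delta.
\end{equation}
Let $\mathbf 1$ be the constant function on $G$. Since $\alpha(\mathbf 1\otimes\hat w)=0$, the element $\omega=\mathbf 1\otimes\hat w\otimes e_{b_0}$ is an integral $1$-cocycle.

\begin{thm}\label{thm-code}
Modulo $2$ we have $H^0(\cC)=0$, and $H^1(\cC)\cong\F$ is generated by $\omega$. Every non-trivial $1$-cocycle of $\cC$, and every non-trivial $1$-cycle of the transposed complex, has at least $c|G|$ non-zero coordinates.
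\end{thm}
\begin{proof}
We work modulo $2$ throughout.

\emph{The cohomology.} Since $G$ is a $2$-group, every non-zero $\F[G]$-module has a non-zero fixed vector, and the ring $\F[G]$ is local and self-injective.

The map $\beta$ commutes with left translations. A fixed vector in its kernel is a constant function, and it vanishes because $V_0\cap V_1=0$. So $\beta$ is injective. It therefore splits equivariantly, with free cokernel of rank $\Delta-\dim V_0-\dim V_1=1$. An equivariant splitting commutes with $\alpha$. Hence $\cC$ is the direct sum of an acyclic complex and the complex $\alpha$ placed in degrees $1,2$. Thus $H^0(\cC)=0$ and $H^1(\cC)\cong\ker\alpha$.

The space $\ker\alpha$ is invariant under right translations. Its only non-zero fixed vector is $\mathbf 1\otimes\hat w$. Suppose that it has dimension greater than one, and choose $f\in\ker\alpha$ whose class modulo this vector is non-zero and fixed. Then $f(gh)=f(g)+\chi(h)\hat w$ for a non-zero homomorphism $\chi:G\to\F$. The equation $(\alpha f)(1)=0$ becomes
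\[
w_\chi=u_0f_0(1)+u_1f_1(1),
\]
contrary to Lemma \ref{lem-local}(3). So $H^1(\cC)\cong\F$.

If $\omega$ were a coboundary, then $\mathbf 1\otimes e_{b_0}$ would be in the image of $\beta$. Its unique preimage would be fixed, hence constant, and so $e_{b_0}\in V_0+V_1$. This is false, so $\omega$ is the generator.

\emph{Cocycles.} A $1$-cochain assigns a word of $V_y$ to each horizontal edge at height $y$, and a word of $U_x$ to each vertical edge at position $x$. We view each word as a function on the squares containing the edge. The cocycle condition says that on each square the four values sum to zero.

Take a non-trivial cocycle which is non-zero on as few edges as possible, and call these edges active. Let $n(z)$ be the number of active edges at a vertex $z=(g,x,y)$. The words at $z$ form a matrix $K$ with columns in $U_x$ and a matrix $R$ with rows in $V_y$. Any other such decomposition of $K+R$ differs from this one by an element of $U_x\otimes V_y$, that is, by the coboundary of a $0$-cochain supported at $z$. Minimality and robustness give $\rho\Delta\, n(z)\leq|K+R|$.

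A square on which $K+R$ is non-zero has an active side which does not contain $z$. This side meets a side $zz'$, and the two sides determine the square. Therefore
\begin{equation}\label{eq-local}
\rho\Delta\, n(z)\leq\sum_{\text{edges }zz'}n(z').
\end{equation}
Let $\mathcal A$ be the normalized adjacency operator of the $2\Delta$-regular $1$-skeleton of $Y_t$. Let $\Pi$ be the orthogonal projection onto the functions which depend only on $(x,y)$. It commutes with $\mathcal A$, and $\mathcal A$ has norm at most $\lambda$ on $\ker\Pi$. By \eqref{eq-local} and the Cauchy--Schwarz inequality,
\begin{equation}
\frac\rho2\|n\|^2\leq\langle n,\mathcal An\rangle\leq\lambda\|n\|^2+\|\Pi n\|^2
\leq\Big(\lambda+\frac{|\mathrm{supp}\,n|}{|G|}\Big)\|n\|^2.
\end{equation}
So $|\mathrm{supp}\,n|\geq\rho|G|/4$, and at least $\rho|G|/8$ edges are active. This argument used only Lemma \ref{lem-local}(1) and the bound on $\lambda$. It therefore applies also to the complex $\cC^\perp$ formed from the maps $\alpha^\perp,\beta^\perp$ of the dual codes $U_x^\perp,V_y^\perp$.

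\emph{Cycles.} Define $(Lf)(g)_a=f(s_ag)_a$ on $\F^G\otimes\F^\Delta$. Then $\alpha(f_0,f_1)=u_0f_0+Lu_1f_1$. Its transpose $\alpha^T$ is identified with $f\mapsto(f\bmod U_0^\perp,\ L^{-1}f\bmod U_1^\perp)$. Consider the two-term complex
\[
\F^G\otimes(\F^\Delta\oplus U_0^\perp\oplus U_1^\perp)\to\F^G\otimes(\F^\Delta\oplus\F^\Delta),\qquad
(f,h_0,h_1)\mapsto(f+h_0,\ L^{-1}f+h_1).
\]
Cancelling $h_0,h_1$ against their images, by Gaussian elimination, leaves $\alpha^T$. Cancelling $f$ against the first summand of the target leaves $L^{-1}\alpha^\perp$. So $\alpha^T$ and $\alpha^\perp$ are homotopy equivalent, by maps and homotopies which are fixed expressions in constant matrices and $L^{\pm1}$. The same holds for $\beta^T$ and $\beta^\perp$, with right translations.

The two sets of operators commute. Their products give a homotopy equivalence from the transpose of $\cC$ to $\cC^\perp$, whose matrices have boundedly many non-zero entries in each column. It sends a non-trivial $1$-cycle to a non-trivial $1$-cocycle of $\cC^\perp$, and increases the size by at most a bounded factor. This proves the bound for cycles.
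\end{proof}

Choose a set of squares whose rows in the second differential form a basis of its mod $2$ row space. Discard the coordinates of all other squares, which we call {\em redundant}. The result is an integral complex $\bar\cC$. Modulo $2$ it has the same cycles, boundaries, cocycles and coboundaries in degree $1$ as $\cC$. So it satisfies Theorem \ref{thm-code}, and in addition $H^2(\bar\cC;\F)=0$.

\section{Linear systoles on products of spheres}\label{sec-main}

\subsection{Sketch of the proof of Theorem \ref{thm-main}}
We realize $\bar\cC$ by cells of dimensions $3,4,5$ attached to $Y_t$. The cocycle $\omega$ gives a map to $S^4$, which is a relative homology equivalence at the prime $2$. A map of degree two is an equivalence at all other primes. The double mapping cylinder of these two maps therefore has the homology of $S^4$, but keeps the mod $2$ systole and cosystole of the code. We suspend this complex, embed it in a ball of linear size, and double its regular neighborhood.

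All maps between the fixed complexes below are chosen to be semialgebraic. The spaces glued from them are then compact semialgebraic sets, and can be triangulated compatibly with any finite collection of semialgebraic subsets \cite[Chapters 8 and 10]{vdD}.

\subsection{Realizing the code}
For $x=0,1$ take a wedge of circles indexed by the basis of $A_x$. For each label $a$ attach a cylinder $S^1\times[0,1]$ to these two wedges. Its end $x$ is attached by a based map whose degrees on the circles form row $a$ of $u_x$. Call the result $P_A$. It projects to $\Theta$, and the base points form a section. Outside the section it has cells of dimensions $1$ and $2$. Define $P_B$ in the same way from $v_0,v_1$.

Let $P$ be the fiberwise smash product $P_A\wedge P_B\wedge S^1$ over $Y_0=\Theta\times\Theta$. That is, in $P_A\times P_B\times S^1$ we identify each point which has a base point among its coordinates with its projection to $Y_0$. The cells of $P\setminus Y_0$ are products of cells, and have dimensions $3,4,5$.

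We need two cellular maps. The first is $\mu:P\to P$, induced by a based map of degree two of the last circle. It commutes with the projection to $Y_0$, and multiplies the cellular chains of $(P,Y_0)$ by $2$.

The second is
\[
\zeta=\zeta_A\wedge\zeta_B\wedge\mathrm{id}:\ (P,Y_0)\to(S^1\wedge S^2\wedge S^1,*)=(S^4,*).
\]
Here $\zeta_B:P_B\to S^2$ collapses the complement of the open $2$-cell labeled $b_0$. The map $\zeta_A:P_A\to S^1$ projects each wedge to its first circle. The first columns of $u_0$ and $u_1$ are equal, so the two ends of each cylinder are mapped with the same degree, and $\zeta_A$ extends over the cylinder as a based homotopy.

Pull $P$ back to $Y_t$, and delete the $5$-cell over each redundant square. Call the result $P_t$, and its projection $p:P_t\to Y_t$. The maps $\mu$ and $\zeta$ induce maps on $P_t$, denoted by the same letters. With suitable orientations, the cellular cochain complex of $(P_t,Y_t)$ is $\bar\cC$ shifted up by $3$, and $\zeta$ pulls the generator back to $\omega$. By Theorem \ref{thm-code},
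\begin{equation}\label{eq-zeta}
\zeta_*:H_*(P_t,Y_t;\F)\to H_*(S^4,*;\F)\quad\mbox{is an isomorphism.}
\end{equation}
As $Y_t$ has dimension $2$, we have $H_4(P_t)=H_4(P_t,Y_t)$. Let $z_0$ be a cycle generating this group.

\subsection{Removing the odd torsion and the fundamental group}
Let $T=T_t$ be the telescope of the tower $(Y_j)$. It has dimension $3$. Define
\begin{equation}
X=P_t\ \cup_\mu\ (P_t\times[0,1])\ \cup_{(p,\zeta)}\ (T\times S^4),
\end{equation}
where one end of the cylinder is attached to $P_t$ by $\mu$, and the other to $Y_t\times S^4$ by $(p,\zeta)$. The space $X$ has dimension $7$ and projects to $T$. Let $Z$ be the mapping cylinder of this projection. It is contractible, has dimension $8$, and contains $T\times D^5$.

\begin{lem}\label{lem-tri}
$Z$ has a bounded triangulation with $O(|G|)$ faces, in which $X$ is a subcomplex and the projection to $T$ is bounded.
\end{lem}
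\begin{proof}
Carry out the construction once for $t=0$, deleting no cells. Triangulate the resulting space compatibly with $T_0\times D^5$, $T_0\times S^4$, $Y_0\times D^5$, the cells of $P$ and of $P\times(0,1)$, and the mapping cylinders over these cells.

The part of $Z$ over $Y_t$ is obtained from a covering of the part over $Y_0$ by deleting lifts of some of these cells and cylinders. So it is a subcomplex of the lifted triangulation. The rest of $Z$ consists of $T_0\times D^5$ and the mapping cylinders of the simplicial coverings $Y_{j+1}\times D^5\to Y_j\times D^5$, for $0\leq j<t$. Decompose these cylinders into prisms, and take the barycentric subdivision of the whole complex.
\end{proof}

\begin{pro}\label{pro-four}
$X$ is homotopy equivalent to $S^4$. The cycle $z_0$, in the first copy of $P_t$, generates $H_4(X)$, and $\Sys_4(X)\geq c|G|$.
\end{pro}
\begin{proof}
The map $\mu$ is an isomorphism on $\pi_1(P_t)=\pi_1(Y_t)$, and $T\times S^4$ is simply connected. So $X$ is simply connected by van Kampen's theorem.

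The subspace $T^+=(Y_t\times[0,1])\cup(T\times\{*\})$ is contractible. With coefficients in any field, the Mayer--Vietoris sequence relative to $T^+$ is
\[
\cdots\to H_i(P_t,Y_t)\xrightarrow{(2,\,\zeta_*)}H_i(P_t,Y_t)\oplus H_i(S^4,*)\to\tilde H_i(X)\to\cdots.
\]
In characteristic other than $2$ the first component is an isomorphism, so $X$ has the homology of $S^4$. In characteristic $2$ the second component is an isomorphism by \eqref{eq-zeta}. In that case the inclusion of $P_t$ induces $H_*(P_t,Y_t)\cong\tilde H_*(X)$, and $X$ again has the homology of $S^4$. Hence $X$ is a simply connected integral homology $4$-sphere, and $X\simeq S^4$.

Collapsing $T\times S^4$ to $T$ gives a map from $X$ to the bounded CW complex
\[
E=P_t\cup_\mu(P_t\times[0,1])\cup_p T.
\]
This map commutes with the projections to $T$, so it is bounded. Since $\mu$ vanishes on the mod $2$ chains of $(P_t,Y_t)$, keeping only the cells of $P_t\setminus Y_t$ defines a chain map $C_*(E)\to C_*(P_t,Y_t)$. It sends any cycle homologous to $z_0$ to a non-trivial cycle of the code, and does not increase its size. So the class of $z_0$ has size at least $c|G|$ in $E$. By Lemma \ref{lem-norm}, the same holds in $X$ with another constant.
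\end{proof}

\subsection{Suspension}
Let $D=[-1,1]^{k-4}$, and put
\begin{equation}
X_k=(X\times D)\cup(Z\times\partial D)\ \subset\ Z\times D,
\end{equation}
with the product cell structure. For $k=4$ this is $X$.

\begin{pro}\label{pro-susp}
$X_k$ is homotopy equivalent to $S^k$, and both $\Sys_k(X_k)$ and $\Sys^k(X_k)$ are at least $c|G|$.
\end{pro}
\begin{proof}
Since $Z$ is contractible, $X_k$ is homotopy equivalent to the join $X*\partial D\simeq S^k$. Keeping only the cells of the form $\sigma\times D$ defines a chain map $C_{*+k-4}(X_k)\to C_*(X)$. Its kernel is the chain complex of $Z\times\partial D$, which has no homology in degrees $k$ and $k-1$. So it induces an isomorphism $H_k(X_k)\cong H_4(X)$, and the systole bound follows from Proposition \ref{pro-four}.

For the cosystole, let $Z_p\subset Z$ be the mapping cylinder of $p:P_t\to Y_t$, on the first copy of $P_t$. Let $Q=(P_t\times D)\cup(Z_p\times\partial D)$, with the cell structure that comes from the CW structure of $P_t$. The inclusion $Q\to X_k$ is bounded. For a cell $\sigma$ of $P_t\setminus Y_t$, put
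\[
\iota(\sigma)=\sigma\times D+(\sigma\times[0,1])\times\partial D\ \in\ C_*(Q).
\]
If $\dim\sigma\geq4$, then $\partial(\sigma\times[0,1])=\sigma+(\partial\sigma)\times[0,1]$ in $Z_p$, and hence $\partial\iota(\sigma)=\iota(\partial\sigma)$. So $\iota(z_0)$ is a cycle, and by the isomorphism above it generates $H_k(X_k)$.

Let $\xi$ be a cocycle of $Q$ which represents the restriction of the generator of $H^k(X_k)$. Then $\xi\circ\iota$ is a $4$-cocycle of $P_t$ with value $1$ on $z_0$. Theorem \ref{thm-code} gives $|\xi|\geq|\xi\circ\iota|\geq c|G|$. Lemma \ref{lem-norm} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
Apply Proposition \ref{pro-thick} to $Z$ with $q=17$. The product
\[
W=N(Z)\times[-2,2]^{k-4}\times[-2,2]^{l-13}
\]
is a PL ball of dimension $k+l$. Subdivide the intervals at the integers, and then subdivide the product cells barycentrically. This gives a bounded triangulation of $W$ with $O(|G|)$ faces. Its interior contains a bounded subdivision of $X_k\times\{0\}$ as a subcomplex.

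Let $\Omega$ be the second derived neighborhood of this subcomplex, and let $M_t$ be the barycentrically subdivided double of $\Omega$. It is a bounded PL triangulation of a closed manifold, with $O(|G|)$ faces.

\emph{The topological type.} By Proposition \ref{pro-susp} we have $\Omega\simeq S^k$. The complex $X_k$ has dimension $k+3$, hence codimension $l-3\geq3$, so $\partial\Omega$ is simply connected. Irwin's embedding theorem \cite[Chapter 7]{RS} says that a map of $S^k$ into a $(k-l+1)$-connected PL $(k+l)$-manifold is homotopic to an embedding if $l\geq3$. So there is a PL sphere $S^k\subset\mathrm{int}\,\Omega$ whose inclusion is a homotopy equivalence.

Let $\Omega_0\subset\mathrm{int}\,\Omega$ be a regular neighborhood of this sphere. By Zeeman's theorem, a PL sphere of codimension at least $3$ in the interior of the ball $W$ is unknotted \cite[Chapter 7]{RS}. Hence $\Omega_0\cong S^k\times D^l$. The cobordism $\Omega\setminus\mathrm{int}\,\Omega_0$ and both its ends are simply connected. By excision it has no integral homology relative to $\partial\Omega_0$. The $h$-cobordism theorem shows that it is a product. Thus $\Omega\cong S^k\times D^l$, and $M_t\cong S^k\times S^l$.

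\emph{The systoles.} Let $j:X_k\to M_t$ be the inclusion into one copy of $\Omega$. Let $r:M_t\to X_k$ be the fold onto $\Omega$ followed by the standard simplicial retraction of the derived neighborhood. Both maps are bounded, and $rj=\mathrm{id}$. The generator of $H_k(X_k)$ is sent by $j$ to the class $a=[S^k\times\mathrm{pt}]$. By Lemma \ref{lem-norm},
\[
C|a|\geq|r_*a|=\Sys_k(X_k).
\]
Any other non-zero class $z$ of dimension $k$ or $l$ lies in $H_l(M_t)$, and has intersection number $1$ with $a$. This is clear for $k\neq l$. For $k=l$ it holds because the orthogonal complement of $a$ is $\{0,a\}$. So the Poincar\'e dual $\xi$ of $z$ satisfies $j^*\xi\neq0$, and
\[
C|z|\geq|j^*\xi|=\Sys^k(X_k).
\]
By Proposition \ref{pro-susp}, both systoles of $M_t$ are at least $c|G_t|$. By Poincar\'e duality, so are both cosystoles. In particular $|M_t|\to\infty$. Since $|M_t|=O(|G_t|)$, the theorem follows. \qed

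\section{Spheres}\label{sec-sphere}
We use the following input.

\begin{thm}[\cite{OAI}]\label{thm-oai}
For every $d\geq3$ there is a tower $(Y_j)$ of $d$-dimensional simplicial complexes which expand in degrees $0,\dots,d-1$, with constants independent of $j$.
\end{thm}

The main theorem of \cite{OAI} is stated for a family, and the construction given there shows that the family is a tower. Its members are the $d$-skeletons of the quotients of one simplicial complex by free actions of the groups $\ker\big(SL_{2d+1}(\mathbb{F}_\ell[x])\to SL_{2d+1}(\mathbb{F}_\ell[x]/(x^j))\big)$, for $j\geq2$ and a fixed odd prime $\ell$. Consecutive groups have constant index. For $d=2$ we take the $2$-skeletons of the tower for $d=3$.

\begin{lem}\label{lem-tel}
If a tower expands in degrees $0,\dots,d-1$, then so do its telescopes.
\end{lem}
\begin{proof}
Write $\pi$ for the maps $Y_j\to Y_{j-1}$. An $i$-cochain of $T_t$ is a pair $F=(f,v)$. Here $f_j\in C^i(Y_j)$ for $-1\leq j\leq t$, and $v_j\in C^{i-1}(Y_j)$, for $0\leq j\leq t$, gives the values on the cylinder cells. The coboundary is
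\begin{equation}\label{eq-tel}
\delta(f,v)=(\delta f_j,\ f_j+\pi^*f_{j-1}+\delta v_j)_j.
\end{equation}

Let $i=0$, so that $v$ is absent. After changing $O(|\delta F|)$ values, each $f_j$ is a constant $c_j$, and the coboundary still has size $O(|\delta F|)$. If the constants are not all equal, let $j$ be the largest index with $c_j\neq c_{j-1}$. Then $|Y_j|=O(|\delta F|)$ by \eqref{eq-tel}. The levels below $j$ have $O(|Y_j|)$ vertices in total, and changing the values there makes $F$ constant.

Let $1\leq i\leq d-1$. Write $f_j=\delta g_j+e_j$, with $\sum_j|e_j|=O(|\delta F|)$. Adding $\delta(g,0)+(e,0)$ to $F$ gives a cochain $(0,v')$ with $\sum_j|\delta v'_j|=O(|\delta F|)$. By expansion in degree $i-1$, after changing $O(|\delta F|)$ more values each $v'_j$ is a coboundary of $Y_j$. If $i\geq2$, then $v'_j=\delta h_j$ and $(0,v')=\delta(0,h)$. If $i=1$, then $v'_j$ is a constant $c_j$, and $(0,v')$ is the coboundary of the function equal to $c_0+\dots+c_j$ on $Y_j$ and to $0$ on $Y_{-1}$.
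\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sphere}]
Let $Z$ be the barycentric subdivision of the telescope $T_t$ of the tower in Theorem \ref{thm-oai}. It is bounded and contractible, and has dimension $d+1$. By Lemma \ref{lem-tel} it expands in degrees $0,\dots,d-1$.

Apply Proposition \ref{pro-thick} with $n=d+1$ and $q=m+1\geq2n+1$. Then $\Sigma_t=\partial N(Z)$ is a bounded PL triangulation of $S^m$, and $|\Sigma_t|\to\infty$. Since $q-n-2\geq d$, it expands in degrees $0,\dots,d-1$. So its $d$-skeleton is an $\epsilon$-coboundary expander for a fixed $\epsilon>0$. The last assertion follows from Gromov's criterion \cite{Gro2,DKW}, by which a family of $\epsilon$-coboundary expanders has the topological overlapping property.
\end{proof}

We end with two remarks on what is not proved here.

\begin{rem}
The bounds $k\geq4$ and $l\geq13$ come from the suspension that defines $\mu$ and from general position. We do not expect them to be sharp. In view of \cite{ABG}, the widest possible range is $k,l\geq2$. We do not know whether $S^2\times S^2$, or any torus, has bounded degree triangulations with linear systoles in two complementary dimensions.
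\end{rem}

\begin{rem}
Our two theorems use different towers. Theorem \ref{thm-main} needs $2$-groups, to compute the homology of the code, while the coverings behind Theorem \ref{thm-sphere} have odd degree. We leave open whether one family of triangulations of $S^k\times S^l$ can have linear systoles and also expand in all degrees below $k$.
\end{rem}

\end{document}
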